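\documentclass[a4paper,12pt]{article}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{The}{Theorem}[subsection]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}

\def\Eproof{{\hfill ///}\medskip}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\OO{{\mathcal O}}
\def\dd{{\mathfrak d}^{-1}}
\def\qq{{\mathfrak q}}
\def\pp{{\mathfrak p}}
\def\rk{\mathop{\rm rk}}

\begin{document}

\title{On Artin's conjecture for systems of diagonal forms over dyadic
fields and imaginary number fields
\thanks{AMS classification: 11D88, 11D72 (11E08, 11P55)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{otherlanguage}{french}
\begin{abstract}
Nous montrons que $r$ formes quadratiques diagonales en plus de $4r$
variables ont un z\'ero commun non trivial sur tout corps $p$-adique,
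m\^eme dyadique, et sur tout corps de nombres contenant $\sqrt{-1}$.
La borne est optimale. Nous \'etablissons aussi la conjecture d'Artin sur
$\QQ_2$ pour les syst\`emes diagonaux de degr\'e $2^\tau\geq 16$.
\end{abstract}
\end{otherlanguage}

\begin{abstract}
We show that $r$ diagonal quadratic forms in more than $4r$ variables have a
nontrivial common zero over every $p$-adic field, dyadic or not, and every
number field which contains $\sqrt{-1}$. This is the bound predicted by Artin
and it is best possible. We also prove Artin's conjecture over $\QQ_2$ for
systems of diagonal forms of degree $2^\tau\geq 16$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Throughout, a $p$-adic field is a finite extension $K$ of $\QQ_p$; it is called
dyadic when $p=2$. We write $\OO$ for its ring of integers, $\pi$ for a
uniformizer, $v$ for the valuation with $v(\pi)=1$ and $q$ for the order of the
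residue field. A system of $r$ diagonal forms of degree $d$ in $n$ variables
will be written as one vector valued form
$$F(x)=a_1x_1^d+\dots+a_nx_n^d,\qquad a_i\in K^r.$$
It is isotropic if it has a zero $x\neq 0$, and anisotropic otherwise. We use
the same words over any field.

Artin conjectured that $r$ forms of degree $d$ in $n>rd^2$ variables have a
nontrivial common zero over a $p$-adic field, and also over a totally imaginary
number field. Terjanian's quartic [Te] shows that this is false for arbitrary
forms. For one diagonal form over $\QQ_p$ it is a theorem of Davenport and
Lewis [Da-Le 1], and the corresponding question for diagonal systems has been
studied since their memoir [Da-Le 2]. There are two difficulties. Congruence
arguments produce solutions which may be singular, so that Hensel's lemma does
not apply to them. Moreover, when $p=2$ and $d$ is a power of $2$, the $d$-th
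powers are unusually sparse among the units.

Let us recall the bounds known to us. Over $\QQ_p$, Low, Pitman and Wolff
[Lo-Pi-Wo] need of the order of $rd^3\log(rd)$ variables, Br\"udern and Godinho
[Br-Go] of the order of $r^3d^2$, and Knapp [Kn] needs $4r^2d^2$. Skinner [Sk]
treats extensions of $\QQ_p$. For $d=2$ one may also use results on arbitrary
quadratic forms. Artin's bound holds for $r=1$ (Hasse), for $r=2$ (Dem'yanov,
see [Bi-Le-Mu]), and for $q\geq(2r)^r$ by a theorem of Heath-Brown [HB];
Martin's bound [Mar], valid for all $q$, is about $2r^2$. None of these
results reaches $4r+1$ when the field is fixed and $r$ is large. Over a totally
imaginary number field, $r=1$ is covered by the Hasse--Minkowski theorem and
$r=2$ by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer [CT-Sa-SD].

In this note we obtain Artin's bound, for every $r$ and with no condition on
the coefficients, in the following cases.
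\begin{enumerate}[-]
\item $d=2$, over any $p$-adic field containing $\sqrt{-1}$, and in particular
over any such dyadic field, however ramified (theorem 3.2.1). The theorem also
covers all fields with $p$ odd, which we need for the next case.
\item $d=2$, over any number field in which $-1$ is a square at the places
above $2$ and $\infty$ (theorem 5.3.1). For instance, $r$ diagonal quadratic
forms in $4r+1$ variables with rational coefficients always have a nontrivial
common zero in Gaussian integers.
\item $d=2^\tau\geq 16$, over $\QQ_2$ (theorem 3.3.1).
\end{enumerate}
The first two bounds are sharp. We do not settle the whole conjecture. In
particular our arguments leave open $d=2$ over dyadic fields without
$\sqrt{-1}$, and $d=4,8$ over $\QQ_2$.

The note is organized as follows. In part 1 we turn anisotropy into a statement
about weighted counts of solutions modulo high powers of $\pi$, and we recall
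the earlier arguments on which the choice of weights is modelled. The weights
are built in part 2. The main one behaves like $|x|^{-1/2}dx$; with this
exponent each negative Gauss integral is cancelled exactly by a positive one at
a finer scale. Part 3 contains the local theorems. Part 4 gives the extremal
examples and the limits of the method. In part 5 we pass to number fields.

\section{Generalities}

We fix a continuous character $\psi:K\to\CC^*$ which is trivial on $\OO$ but
not on $\pi^{-1}\OO$. After multiplying $F$ by a constant we assume that
$a_i\in\OO^r$ for all $i$.

\subsection{Anisotropic systems}

\begin{Lem}.--- Suppose that $F$ is anisotropic. There is an integer $c\geq 0$
such that, for all $k\geq1$ and $x\in\OO^n$,
$$F(x)\equiv 0 \bmod \pi^{dk+c}\quad\Longrightarrow\quad x\equiv0\bmod\pi^k.$$
\end{Lem}
{\it Proof.} The map $F$ does not vanish on the compact set $\OO^n-\pi\OO^n$,
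so for some $c$ it does not vanish there modulo $\pi^c$. If $x=\pi^jx'$ with
$x'$ in this set and $j<k$, then $F(x)=\pi^{dj}F(x')$ is nonzero modulo
$\pi^{dj+c}$, hence modulo $\pi^{dk+c}$. \Eproof

\subsection{Counting with weights}

\begin{Def}.--- {\rm A {\it weight} is a finite complex measure $\mu$ on $\OO$.
Its {\it transform} in degree $d$ is the function on $K/\OO$ given by
$$\hat\mu(b)=\int_\OO\psi(bx^d)\,d\mu(x).$$}
\end{Def}

Put $\Lambda_m=(\pi^{-m}\OO/\OO)^r$, and denote the standard scalar product by
a dot.

\begin{Lem}.--- For any weights $\mu_1,\dots,\mu_n$ one has
$$\sum_{\lambda\in\Lambda_m}\ \prod_{i=1}^n\hat\mu_i(\lambda\cdot a_i)
=q^{mr}\,(\mu_1\otimes\dots\otimes\mu_n)
\{x\in\OO^n: F(x)\equiv0\bmod\pi^m\}.$$
\end{Lem}
{\it Proof.} The product is the integral of $\psi(\lambda\cdot F(x))$. The sum
of this function over $\lambda$ is $q^{mr}$ if $F(x)\equiv0\bmod\pi^m$, and $0$
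otherwise. \Eproof

\subsection{Earlier arguments}

Over ${\mathbb F}_q((t))$, Lang [La] obtains Artin's bound by treating $k$
digits of each variable at once and letting $k$ grow, so that nonsingular
solutions are never needed. We also let $k$ grow. Carries prevent us from using
the digits as independent unknowns, and we estimate the left side of 1.2.2
instead, in two ways.

If all the transforms are nonnegative, the sum is at least its term
$\lambda=0$. This is the principle of Delsarte's bound [De]; for squares compare
Kamae and Mend\`es France [Ka-MF]. If all the transforms are highly divisible
by $p$, then so is the sum, as in Ax's refinement of the Chevalley--Warning
theorem [Ax]. In 3.3 we use products of factors $1-\zeta\chi$, with $\chi$ a
character value and $\zeta$ a root of unity at our disposal. Such products are
a standard tool for zero-sum problems, due to van Emde Boas and Kruyswijk (see
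[Al-Gr-Po], \S 1). Below, apart from textbook facts, the only result used
without proof is Horn's theorem, stated in 5.1.

\section{Construction of weights}

\subsection{Gauss integrals}

Let $m_j$ be the Haar measure of total mass $1$ on $\pi^j\OO$, and put
$$g_j(b)=\int\psi(bx^2)\,dm_j(x).$$
The following is an elementary form of the classical duality for quadratic
characters (cf. [We]). It holds for every $p$.

\begin{Lem}.--- Let $b\in K^*$ and $\nu=-v(2b)$.
\begin{enumerate}[i)]
\item If $2j\geq\nu$, then $g_j(b)$ is $0$ or $1$.
\item If $2j<\nu$, then $q^{-j/2}|g_j(b)|=q^{-(\nu-j)/2}g_{\nu-j}(b)$.
\end{enumerate}
\end{Lem}
{\it Proof.} The character $x\mapsto\psi(2bhx)$ is trivial on $\pi^j\OO$ if and
only if $h\in\pi^{\nu-j}\OO$. If $2j\geq\nu$ it follows that
$x\mapsto\psi(bx^2)$ is a character of $\pi^j\OO$, whence i). If $2j<\nu$, then
$$|g_j(b)|^2=\iint\psi(bh^2+2bhx)\,dm_j(x)\,dm_j(h)=q^{2j-\nu}g_{\nu-j}(b).$$
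By i) the last factor is $0$ or $1$, and ii) follows on taking square roots.
\Eproof

\subsection{A weight with nonnegative transform}

\begin{Pro}.--- Let $d=2$ and $\mu=\sum_{j\geq0}q^{-j/2}m_j$. Let
$M=(1-q^{-1/2})^{-1}$ be the total mass of $\mu$.
\begin{enumerate}[i)]
\item For $k\geq0$ one has $\mu(\pi^k\OO)\leq 2Mq^{-k/2}$.
\item If $-1$ is a square in $K$, then $\hat\mu(b)\geq0$ for every $b\in K$.
\end{enumerate}
\end{Pro}
{\it Proof.} We have
$$\mu(\pi^k\OO)=\sum_{0\leq j<k}q^{j/2-k}+\sum_{j\geq k}q^{-j/2},$$
and each of the two sums is at most $Mq^{-k/2}$.

For ii) we may suppose $b\neq0$. The substitution $x\mapsto\sqrt{-1}\,x$
preserves $m_j$ and changes $g_j(b)$ into its complex conjugate. Hence all the
terms of the absolutely convergent series
$$\hat\mu(b)=\sum_{j\geq0}q^{-j/2}g_j(b)$$
are real. Pair each index $j$ such that $0\leq j<\nu/2$ with the index
$\nu-j>\nu/2$. These pairs are disjoint, and each has a nonnegative sum by
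2.1.1.ii). The remaining terms are nonnegative by 2.1.1.i). \Eproof

\subsection{Weights with a prescribed transform}

Here $d$ is arbitrary, and we assume given an integer $\gamma$ such that
$$1\leq\gamma\leq d,\qquad 1+\pi^\gamma\OO\subset(\OO^*)^d.$$
Fix a set of representatives for $K/\OO$. For $b\in K$ let $s$ be the
representative of $\pi^\gamma b$, and define the {\it truncation}
$$\langle b\rangle=b-\pi^{-\gamma}s\ \in\ \pi^{-\gamma}\OO.$$
Thus $b-\langle b\rangle$ depends only on $\pi^\gamma b$ modulo $\OO$, and
$\langle b\rangle$ modulo $\OO$ depends only on $b$ modulo $\OO$.

\begin{Pro}.--- Let $k\geq1$ and $m\geq dk$. Let $U\subset\OO^*$ be finite and,
for $0\leq j<k$, let
$$P_j(b)=1+\sum_{u\in U}c_{j,u}\,\psi(\langle\pi^{dj}b\rangle u^d),
\qquad c_{j,u}\in\CC.$$
There is a weight $\mu$ with finite support, whose restriction to $\pi^k\OO$ is
the unit mass at $0$, such that $\hat\mu(b)=\prod_{j<k}P_j(b)$ for all
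$b\in\pi^{-m}\OO$.
\end{Pro}
{\it Proof.} We use the identity
$$\prod_{j<k}P_j=1+\sum_{j<k}(P_j-1)\prod_{j<l<k}P_l.$$
For $l>j$, the value $P_l(b)$ depends only on $\pi^{dl}b$ modulo $\OO$. As
$\gamma\leq d$, it depends only on $\pi^{dj+\gamma}b$ modulo $\OO$. The same is
true of $\langle\pi^{dj}b\rangle-\pi^{dj}b$. So on $\pi^{-m}\OO$ we have
$$\prod_{j<k}P_j(b)=1+\sum_{j<k}\ \sum_{u\in U}\psi(b\pi^{dj}u^d)H_{j,u}(b),$$
where $H_{j,u}$ is a function on the finite group
$\pi^{-m}\OO/\pi^{-dj-\gamma}\OO$. Such a function is a linear combination of
characters $b\mapsto\psi(bz)$ with $z\in\pi^{dj+\gamma}\OO$. For these $z$ the
element $\pi^{dj}u^d+z$ equals $x^d$ for some $x$ with $v(x)=j<k$. Therefore
the product is $1$ plus a finite linear combination of functions $\psi(bx^d)$
with $x\in\OO-\pi^k\OO$, as required. \Eproof

The masses of $\mu$ away from $0$ may have large denominators. This does no
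harm, since they will never have to be estimated.

\section{Weights and $p$-adic zeros}

\subsection{Notation}

The proofs in this part are by contradiction. We suppose $F$ anisotropic, take
$c$ as in 1.1.1 and put $m=dk+c$, where $k$ is a large integer. We fix an
extension $v_p$ of the $p$-adic valuation to the algebraic numbers in $\CC$,
with $v_p(p)=1$ and $v_p(0)=\infty$. If the $\mu_i$ are weights given by 2.3.1,
then only $x=0$ contributes to the right side of 1.2.2, and so
$$(*)\qquad\sum_{\lambda\in\Lambda_m}\ \prod_{i=1}^n
\hat\mu_i(\lambda\cdot a_i)=q^{mr}.$$

\subsection{Quadratic forms}

\begin{The}.--- Let $K$ be a $p$-adic field; if $p=2$ assume that $-1$ is a
square in $K$. Then every system of $r$ diagonal quadratic forms in $n>4r$
variables over $K$ is isotropic.
\end{The}
{\it Proof.}
\begin{enumerate}[A.---]
\item Suppose that $-1$ is a square in $K$. Apply 1.2.2 with every $\mu_i$
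equal to the weight $\mu$ of 2.2.1. All the terms on the left are nonnegative,
and the term $\lambda=0$ is $M^n$. The set on the right lies in
$(\pi^k\OO)^n$, and $\mu$ is a positive measure. Hence
$$M^n\leq q^{(2k+c)r}\,(2M)^n\,q^{-kn/2}.$$
Letting $k\to\infty$ gives $n\leq4r$, a contradiction.

\item Suppose that $p$ is odd. Apply 2.3.1 with $\gamma=1$, with $U$ a set of
representatives of the nonzero classes modulo $\pi$, and with all $c_{j,u}=1$.
Then $P_j(b)$ is a quadratic Gauss sum over the residue field: either it equals
$q$ or its square is $\pm q$. So each term on the left of $(*)$ has valuation
at least $nk\,v_p(q)/2$. Hence $(2k+c)r\geq nk/2$ for all $k$, and again
$n\leq4r$. \Eproof
\end{enumerate}

\subsection{Degree a power of 2}

\begin{The}.--- Let $d=2^\tau$ with $\tau\geq4$. Every system of $r$ diagonal
forms of degree $d$ in $n\geq rd^2$ variables over $\QQ_2$ is isotropic.
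\end{The}
{\it Proof.} We have $(1+4\ZZ_2)^d=1+4d\ZZ_2$, so 2.3.1 applies with $\pi=2$,
$\gamma=\tau+2$ and $U=\{1\}$. For any $4d$-th roots of unity $\zeta_{ij}$
($1\leq i\leq n$, $0\leq j<k$), formula $(*)$ gives
$$(**)\qquad\sum_{\lambda\in\Lambda_m}\ \prod_{i,j}
\Bigl(1-\zeta_{ij}\,\psi(\langle2^{dj}\lambda\cdot a_i\rangle)\Bigr)=2^{mr}.$$
We shall choose the $\zeta_{ij}$ so that every term on the left has valuation
greater than $mr$, which is absurd.

\begin{enumerate}[A.---]
\item Let $\zeta$ be a uniformly distributed $4d$-th root of unity, and put
$w=2d\,v_2(1-\zeta)$. For $0\leq h<\gamma$, the order of $\zeta$ is
$2^{\gamma-h}$ with probability $2^{-h-1}$, and then $w=2^h$. Otherwise
$\zeta=1$ and $w=\infty$. Take $z=0.9$, with $z^\infty=0$. The expectation $E$
of $z^w$ satisfies
$$E\leq\frac z2+\frac{z^2}4+\frac{z^4}8+\frac{z^8}{16}+\frac{z^{16}}{16}
<0.774<0.956\,z^2.$$
As $0.956<1-\frac{\log2}{16}<2^{-1/16}\leq2^{-1/d}$, we get
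$2^{1/d}E/z^2<1$.

\item Choose the $\zeta_{ij}$ independently and uniformly. The numbers
$\psi(\langle\,\cdot\,\rangle)$ are $4d$-th roots of unity. So, for a fixed
$\lambda$, the $nk$ factors in $(**)$ are independent and distributed like
$1-\zeta$. By Markov's inequality their product has valuation at most $mr$ with
probability at most $z^{-2dmr}E^{nk}$. The probability that this happens for at
least one $\lambda$ is therefore at most
$$2^{mr}z^{-2dmr}E^{nk}\leq(2z^{-2d})^{cr}\,(2^{1/d}E/z^2)^{d^2rk},$$
where we used $E<1$ and $n\geq rd^2$. By A this is less than $1$ for large $k$,
so the required choice exists. \Eproof
\end{enumerate}

\section{Examples}

\subsection{Systems in $4r$ variables}

The norm form of the quaternion division algebra over $K$ is an anisotropic
diagonal form in $4$ variables. Taking $r$ copies of it in disjoint sets of
variables gives an anisotropic system with $n=4r$. If $K$ is a completion of a
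number field $L$, the coefficients can be taken in $L$, because the square
classes of $K^*$ are open. So theorems 3.2.1 and 5.3.1 are sharp for every $r$
and for every field to which they apply.

\subsection{Where the method stops}

Over $\QQ_2$, with $\psi(1/4)=\sqrt{-1}$, one finds $g_0(1/4)=(1+\sqrt{-1})/2$
and $g_j(1/4)=1$ for $j\geq1$. Thus the transform in 2.2.1 is not real. No
other weight repairs this. If $\hat\mu$ is real, the image of $\mu$ under
$x\mapsto x^2$ is carried to its complex conjugate by $y\mapsto-y$; when $-1$
is not a square, that image must then be concentrated at $0$. The construction
of 2.3 does not apply either, since one would need $\gamma\geq3>d$. For $d=4,8$
it applies, but the estimate in step A of 3.3.1 is too weak. We do not know
whether Artin's bound holds for all $r$ in these cases.

\section{Diagonal quadratic forms over a number field}

From now on $d=2$, and $L$ is a number field such that {\it $-1$ is a square in
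every completion of $L$ above $2$ or $\infty$}. In particular $L$ is totally
imaginary. We combine 3.2.1 with the circle method. Over $\QQ$, the use of a
partition of the coefficients into bases for this purpose is found in Br\"udern
and Cook [Br-Co] (see also [Lo-Pi-Wo]); for the circle method in number fields
see [Bi]. We include the details needed here.

\subsection{Minimal systems}

For $J\subset\{1,\dots,n\}$ let $\rk J$ be the rank of $(a_i)_{i\in J}$.

\begin{Def}.--- {\rm The system $F$ is {\it minimal} if $r\geq1$, $n=4r+1$, and
$|J|\leq4\rk J$ for every proper subset $J$.}
\end{Def}

It suffices to treat minimal systems. Indeed, if $n>4r$, choose $I$ minimal for
inclusion with $|I|>4\rk I$, and set the other variables equal to $0$. If
$\rk I=0$ there is an obvious zero. Otherwise $|I|=4\rk I+1$, and the subsystem
is minimal as a system with values in the span of its coefficients.

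Horn's theorem [Ho] says that a finite family of vectors can be partitioned into
$t$ linearly independent subfamilies if $|J|\leq t\rk J$ for all its subfamilies
$J$. So in a minimal system {\it any $4r$ of the vectors $a_i$ split into four
bases of $L^r$}.

\begin{Lem}.--- A minimal system has, over every completion $K$ of $L$, a zero
at which its Jacobian matrix has rank $r$.
\end{Lem}
{\it Proof.} The image of the Jacobian matrix at $x$ is the span $V$ of the
$a_i$ with $x_i\neq0$. Choose a zero $x$, possibly trivial, with $\dim V$
maximal, and suppose that $V\neq K^r$. The set $J=\{i:a_i\in V\}$ is proper, so
$|J|\leq4\dim V$ and its complement has more than $4\dim(K^r/V)$ elements. By
3.2.1, or by linear algebra if $K=\CC$, there is $x'\neq0$ supported outside
$J$ with $F(x')\in V$. The map $F:K^J\to V$ is a submersion at $x$. So for
small $t\neq0$ there is $y\in K^J$ close to $x$ with $F(y)=-t^2F(x')$. Then
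$y+tx'$ is a zero whose span is strictly larger than $V$, a contradiction.
\Eproof

\subsection{Exponential sums}

Let $D=[L:\QQ]$, let $A$ be the ring of integers and $\dd$ the inverse
different. On $L_\infty=L\otimes\RR=\CC^{D/2}$ put $|x|=\max_\sigma|x_\sigma|$
and $e(x)=\exp(2\pi\sqrt{-1}\,{\rm Tr}\,x)$, where $\pi$ now has its usual
meaning. Let $\TT=L_\infty/\dd$, with Haar measure of mass $1$, and let
$\|\alpha\|$ be the distance from $\alpha$ to $\dd$. Fix a smooth function
$w:L_\infty\to[0,1]$, equal to $1$ near $0$ and supported in $|x|\leq1$. For
large $X$ put
$$\theta(\alpha)=\sum_{x\in A}w(x/X)\,e(\alpha x^2),\qquad\alpha\in\TT.$$
Implied constants do not depend on $X$ or $\alpha$.

\begin{Lem}.---
\begin{enumerate}[i)]
\item For $\epsilon>0$ one has $\int_\TT|\theta|^4\ll X^{2D+\epsilon}$.
\item Let $0<\delta<1/2$. If $|\theta(\alpha)|\geq X^{D-\delta}$, there is a
positive integer $t\ll X^{2\delta}$ with $\|t\alpha\|\ll X^{2\delta-2}$.
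\end{enumerate}
\end{Lem}
{\it Proof.} i) The integral is at most the number of solutions of
$x_1^2-x_2^2=x_3^2-x_4^2$ in $A$ with $|x_i|\leq X$. There are $O(X^{2D})$
solutions for which both sides vanish. For the others fix $x_3,x_4$. Then
$x_1-x_2$ determines $x_1,x_2$, and it divides a given nonzero element of norm
$O(X^{2D})$. This element has $O(X^{\epsilon/2})$ ideal divisors. By the unit
theorem each of them has $O((\log X)^D)$ generators $y$ with $|y|\leq2X$.

ii) Lift $\alpha$ to $L_\infty$. Expanding $|\theta|^2$ and applying Poisson
summation to the function $x\mapsto w((x+h)/X)w(x/X)e(2\alpha hx)$, we get
$$|\theta(\alpha)|^2\ll X^D\sum_{h\in A,\ |h|\leq2X}
(1+X\|2\alpha h\|)^{-D-1}.$$
Fix $\kappa>0$ with $2\kappa^2<|b|$ for all nonzero $b\in\dd$, and let
$${\cal B}=\{h\in A:\ |h|\leq\kappa X,\ \|2\alpha h\|\leq\kappa/X\}.$$
Cut the set $|h|\leq2X$ into $O(1)$ pieces of diameter at most $\kappa X$, and
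cut $L_\infty$ into equal cubes of diameter $\kappa/X$. Label $h$ by its piece
and by the cube containing a shortest representative of $2\alpha h$ modulo
$\dd$. Two elements with the same label differ by an element of $\cal B$.
Summing over the labels gives $|\theta(\alpha)|^2\ll X^D|{\cal B}|$. Hence
$|{\cal B}|\gg X^{D-2\delta}$, and $\cal B$ contains some $h_0\neq0$.

For $h\in{\cal B}$ write $2\alpha h=b_h+\eta_h$ with $b_h\in\dd$ and
$|\eta_h|\leq\kappa/X$. The element
$h_0b_h-hb_{h_0}=h\eta_{h_0}-h_0\eta_h$ of $\dd$ has size at most $2\kappa^2$,
so it is zero. Put
$$\rho=b_{h_0}/h_0,\qquad\beta=2\alpha-\rho,\qquad
\qq=\{h\in A:\rho h\in\dd\}.$$
Then $b_h=\rho h$ and $\eta_h=\beta h$. So $\cal B$ lies in the ideal $\qq$ and
in the polydisc
$$|h_\sigma|\leq R_\sigma:=\kappa X/\max(1,X^2|\beta_\sigma|).$$
Every nonzero $h\in\qq$ satisfies $\prod_\sigma|h_\sigma|^2\geq N\qq$. In
particular $\Pi:=\prod_\sigma R_\sigma^2\geq N\qq$. Let
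$s=\frac13(N\qq/\Pi)^{1/D}$. Our polydisc is covered by $O(s^{-D})$ polydiscs
of radii $sR_\sigma$, each containing at most one point of $\qq$. Thus
$|{\cal B}|\ll\Pi/N\qq$, which gives
$$N\qq\ \prod_\sigma\max(1,X^2|\beta_\sigma|)^2\ll X^{2\delta}.$$
Take $t=2N\qq$. Since $N\qq\in\qq$, we have
$\|t\alpha\|\leq N\qq\,|\beta|\ll X^{2\delta-2}$. \Eproof

Let $\Gamma=L/\dd$, the torsion subgroup of $\TT$. For $\rho\in\Gamma$ let
$S(\rho)$ be the mean value of the periodic function $e(\rho x^2)$ on $A$. For
$\beta\in L_\infty$ let $I(\beta)=\int w(x)e(\beta x^2)\,dx$. Here $dx$ gives
covolume $1$ to $A$, and below $d\beta$ gives covolume $1$ to $\dd$.

\begin{Lem}.--- For $s>4$, the sum $\sum_\Gamma|S|^s$ and the integral
$\int|I|^s\,d\beta$ are finite.
\end{Lem}
{\it Proof.} Let $\qq$ be the annihilator of $\rho$. On squaring, one sees that
$|S(\rho)|^2$ is at most the density of $\{h\in A:2h\in\qq\}$, hence at most
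$2^D/N\qq$. At most $N\qq$ elements $\rho$ have annihilator $\qq$, and
$\sum_\qq N\qq^{1-s/2}$ converges. Similarly, squaring and integrating by parts
gives
$$|I(\beta)|^2\ll\int_{|h|\leq2}\prod_\sigma(1+|\beta_\sigma h_\sigma|)^{-3}\,dh
\ll\prod_\sigma(1+|\beta_\sigma|)^{-2},$$
and $(1+|z|)^{-s}$ is integrable on $\CC$. \Eproof

\subsection{Existence of a zero}

\begin{The}.--- Let $L$ be a number field such that $-1$ is a square in every
completion above $2$ or $\infty$, for example a number field containing
$\sqrt{-1}$. Then every system of $r$ diagonal quadratic forms in $n>4r$
variables over $L$ is isotropic.
\end{The}
{\it Proof.} By 5.1 we may suppose that $F$ is minimal, that $a_i\in A^r$, and
that $a_1,\dots,a_r$ is a basis of $L^r$. Let
$${\cal N}(X)=\sum_{x\in A^n,\ F(x)=0}\ \prod_iw(x_i/X)
=\int_{\TT^r}\prod_i\theta(\alpha\cdot a_i)\,d\alpha.$$
The trivial zero contributes $1$, so it is enough to show that
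${\cal N}(X)/X^{D(2r+1)}$ has a positive limit.

Put $\eta=1/(2Dr+4)$ and $\delta=\eta/(3r)$. Let $\mathfrak M$ be the set of
points $\rho+\beta\in\TT^r$, where $\rho\in\Gamma^r$ has order at most $X^\eta$
and $\beta\in L_\infty^r$ satisfies $\max_j|\beta_j|\leq X^{\eta-2}$. Two
distinct such $\rho$ are at distance $\gg X^{-2\eta}$, so this representation
is unique for large $X$. There are at most $X^{\eta(Dr+1)}$ of them, so
$\mathfrak M$ has measure $O(X^{\eta(2Dr+1)-2Dr})$.

\begin{enumerate}[A.---]
\item We first bound the integral outside $\mathfrak M$. Choose a positive
integer $t_0$ with $t_0A^r\subset Aa_1+\dots+Aa_r$. Suppose that
$|\theta(\alpha\cdot a_i)|\geq X^{D-\delta}$ for all $i\leq r$. Let $t_i$ be
the integers given by 5.2.1.ii), and let $t=t_0t_1\cdots t_r$. Then
$t\ll X^{2r\delta}$ and $\|t\alpha_j\|\ll X^{2r\delta-2}$ for all $j$, so
$\alpha\in\mathfrak M$ when $X$ is large.

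Thus at each point outside $\mathfrak M$ some factor $\theta(\alpha\cdot a_i)$
has modulus less than $X^{D-\delta}$. For each $i$, split the other $4r$
vectors into four bases. For a basis $B$, the map
$\alpha\mapsto(\alpha\cdot a_l)_{l\in B}$ is a surjective endomorphism of
$\TT^r$, so it preserves the measure. By H\"older's inequality and 5.2.1.i),
the integral outside $\mathfrak M$ is
$$\ll X^{D-\delta}\Bigl(\int_\TT|\theta|^4\Bigr)^r=o(X^{D(2r+1)}).$$

\item On $\mathfrak M$, split each sum $\theta$ into classes modulo the order
of $\rho$, and compare the sum over each class with an integral. The mesh is
$O(X^\eta)$, and the function $w(x/X)e((\beta\cdot a_i)x^2)$ has gradient
$O(X^{\eta-1})$. Hence
$$\theta((\rho+\beta)\cdot a_i)=X^DS(\rho\cdot a_i)\,I(X^2\beta\cdot a_i)
+O(X^{D-1+2\eta}).$$
After multiplying and integrating over $\mathfrak M$, the total error is
$$O(X^{D(2r+1)-1+\eta(2Dr+3)})=o(X^{D(2r+1)}).$$
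Therefore ${\cal N}(X)/X^{D(2r+1)}$ tends to $\mathfrak S\,\mathfrak J$, where
$${\mathfrak S}=\sum_{\rho\in\Gamma^r}\prod_iS(\rho\cdot a_i),\qquad
{\mathfrak J}=\int_{L_\infty^r}\prod_iI(\beta\cdot a_i)\,d\beta,$$
provided that both converge absolutely.

\item Let us check this convergence. Omitting each index in turn, we obtain a
list of $4n$ bases $B$ in which every index occurs $4r$ times. H\"older's
inequality gives
$$\sum_\rho\prod_i|S(\rho\cdot a_i)|\leq\prod_B\Bigl(\sum_\rho\prod_{i\in B}
|S(\rho\cdot a_i)|^{n/r}\Bigr)^{1/(4n)}
\ll\Bigl(\sum_\Gamma|S|^{n/r}\Bigr)^r,$$
because $\rho\mapsto(\rho\cdot a_i)_{i\in B}$ has finite kernel. As $n/r>4$,
this is finite by 5.2.2. The same argument applies to $\mathfrak J$.

\item It remains to prove positivity. By the Chinese remainder theorem,
$\mathfrak S$ is the absolutely convergent product, over the prime ideals of
$A$, of
$${\mathfrak S}_\pp=\lim_{m\to\infty}N\pp^{\,m(r-n)}\,
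\#\{x\in(A/\pp^m)^n:F(x)=0\}.$$
Lemma 5.1.2 gives a nonsingular $\pp$-adic zero, which we may scale to be
integral. Hensel's lemma then gives ${\mathfrak S}_\pp>0$. Hence
${\mathfrak S}>0$.

The image under $F$ of the positive measure $\prod_iw(x_i)\,dx_i$ has Fourier
transform $\prod_iI(\beta\cdot a_i)$, which is integrable. So this image has a
continuous density, whose value at $0$ is $\mathfrak J$. By 5.1.2 there is a
zero $x\in L_\infty^n$ at which $F$ is a submersion. After scaling we may
suppose that $w=1$ near every $x_i$. The density is then bounded below by a
positive constant near $0$, so ${\mathfrak J}>0$. \Eproof
\end{enumerate}

\end{document}
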